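\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Classification by action variables]{Action Variables and the
Classification of Integrable Hamiltonian Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a symplectic classification of smooth integrable Hamiltonian systems with
nondegenerate singularities of any corank. A generic system is determined by its
topology, its action variables and its Lagrangian class. For a larger class of
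systems, which contains all the real-analytic nondegenerate ones, two explicit
families of Taylor series complete the list of invariants.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about deciding when two integrable Hamiltonian systems are the same as
singular Lagrangian fibrations. We first recall what is known.

Without singular fibers, the answer is due to Duistermaat \cite{Du} and to Dazord and
Delzant \cite{DD}. The invariants are a characteristic class and the integral affine
structure which the action variables define on the base. Boucetta and Molino \cite{BM}
added elliptic singularities.

Zung \cite{Z2} treated general singularities. Under five hypotheses, (H1)--(H5), he
showed that a {\it Chern class} decides whether two roughly topologically equivalent
systems are topologically equivalent. Under two more, (H6) and (H7), he showed that a
{\it Lagrangian class} decides whether two roughly symplectically equivalent systems
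are symplectically equivalent. He verified the hypotheses for nondegenerate
singularities satisfying the stability, or non-splitting, condition of \cite{Z1}. The
limitation of the second theorem lies in the words ``roughly symplectically
equivalent''. One must already have a symplectomorphism near every singular fiber, and
\cite{Z2} leaves open how to tell whether there is one.

This semi-local problem was solved in one degree of freedom by Dufour, Molino and
Toulet \cite{DMT} (see also \cite{BF}), and for focus-focus fibers by V\~u Ng\d{o}c
\cite{Vu} and by Pelayo and Tang \cite{PT}. Global classifications in dimension four
followed \cite{PV,T2}. Dullin and V\~u Ng\d{o}c \cite{DV} constructed invariants of
hyperbolic-hyperbolic points, and Wacheux \cite{Wa} found the asymptotics of the
actions near semitoric singularities in any dimension.

These results suggest that the actions alone should determine a singularity. Bolsinov,
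Matveev, Miranda and Tabachnikov \cite[Section 2]{BMMT} ask under which assumptions this
principle is a theorem. Tang \cite{T1} showed that it fails for focus-focus fibers with
several pinch points. The best positive result in higher corank that we know of is
due to Kudryavtseva and Oshemkov, and is reported in \cite{KM}: in the real-analytic
category, the actions determine the nondegenerate singularities which satisfy the
connectedness condition of \cite{KO}. Kudryavtseva and Martynchuk \cite{KM} point out
that the smooth case is open, and settle it for parabolic orbits and cuspidal tori.

Here we treat smooth nondegenerate singularities of every corank and Williamson type,
and so remove the assumption of rough symplectic equivalence from Zung's theorem.

We now state the results. An {\it integrable system} is a proper map
$\pi:(M^{2n},\omega)\to O$ onto a paracompact Hausdorff space. Near each fiber, its
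fibers $N_x=\pi^{-1}(x)$ are required to be the connected components of the level sets
of a moment map $F=(F_1,\dots,F_n)$, whose components commute and are independent
almost everywhere. A function on $O$ is {\it smooth} if its pull-back is. The
{\it orbits} are those of the Hamiltonian flows of all such functions.

\begin{define}
A {\it rough equivalence} between $\pi:M\to O$ and $\pi':M'\to O'$ consists of a
homeomorphism $\psi:O\to O'$, an open cover $(U_i)$ of $O$, and homeomorphisms
$\Psi_i:\pi^{-1}(U_i)\to\pi'^{-1}(\psi(U_i))$ over $\psi$ which send orbits to orbits
and induce the same map on orbits over the overlaps. It {\it preserves the actions} if
$\psi$ identifies the smooth functions on $O$ and $O'$ and if, for each cycle $\gamma$
on a regular fiber, $\psi$ identifies the differentials of the action integrals of
$\gamma$ and of $\Psi_i(\gamma)$. A map is {\it compatible} with the rough equivalence
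if it induces the same map on orbits as the $\Psi_i$.
\end{define}

As in \cite{Z2}, let $\cZ^1$ be the sheaf of differentials of smooth functions on $O$,
and let $\cR\subset\cZ^1$ be the affine monodromy sheaf, which consists of the forms
whose time-one map is the identity. The words {\it tame} and {\it generic} are defined
in Subsection \ref{ss:hyp}.

\begin{thm}\label{thm:generic}
Let $M$ and $M'$ be nondegenerate systems, with $M$ generic, related by a rough
equivalence which preserves the actions. Then there is a compatible symplectomorphism
near every fiber. Hence the Lagrangian class $\mu_L\in H^1(O,\cZ^1/\cR)$ and the Chern
class $\mu_C\in H^2(O,\cR)$ of $M'$ relative to $M$ are defined. Moreover:

a) There is a compatible symplectomorphism $M\to M'$ if and only if $\mu_L=0$.

b) The following are equivalent: {\rm(i)} $\mu_C=0$; {\rm(ii)} there is a compatible
homeomorphism $\Phi:M\to M'$ which preserves the actions; {\rm(iii)} there is such a
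$\Phi$ which is a diffeomorphism and satisfies $\Phi^*\omega'=\omega+\pi^*\beta$ for a
closed 2-form $\beta$ on $O$.
\end{thm}

Thus generic singular fibers carry no symplectic invariants other than the actions,
which answers the question of \cite{BMMT} for these fibers. If $H^2(O,\R)=0$, any
topological equivalence of generic systems which preserves the actions can be replaced
by a symplectic one.

Non-generic fibers do carry further invariants. In Section \ref{s:periods} we attach a
{\it Birkhoff series} to each passage of a path through a saddle, and a
{\it regularized period} to each loop in a fiber. There are no others:

\begin{thm}\label{thm:tame}
Let $M$ and $M'$ be related by a rough equivalence, and let $\Sigma\subset O$ be
closed, possibly empty. Over $O\setminus\Sigma$, assume that both systems are
nondegenerate, that $M$ is tame, and that the actions, the Birkhoff series and the
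regularized periods are preserved. Near each point of $\Sigma$, assume that there is a
compatible symplectomorphism and that $M$ satisfies {\rm(H7)}. Then there is a
compatible symplectomorphism near every fiber, the class $\mu_L$ is defined, and there
is a compatible symplectomorphism $M\to M'$ if and only if $\mu_L=0$.
\end{thm}

Here (H7) says that a symplectomorphism which preserves every orbit is, near each
fiber, the time-one map of a smooth function on $O$. For $\Sigma=O$ the theorem is
Zung's symplectic classification. For $\Sigma=\emptyset$ it assumes no
symplectomorphism in advance, and the three families of invariants are preserved by
any symplectic equivalence. So they solve the semi-local problem for all tame
nondegenerate fibers.

Tame systems include the real-analytic nondegenerate ones and the smooth ones whose
bifurcation diagram near each fiber can be straightened to that of a linear model.
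Generic systems include those of the second kind with one compact orbit in each fiber.
They may also have splitting singularities, which are excluded in \cite{Z1,Z2}. Our
equivalences are smooth, not analytic. We do not classify degenerate singularities, and
we sharpen Zung's topological theorem only when the actions are preserved.

The proofs correct a given homeomorphism by translations along the fibers. The
obstruction is a holonomy with values in Taylor series. A gluing theorem of
\L ojasiewicz takes the place of analytic continuation, and a recurrence argument shows
that for generic systems the regular tori detect all of the holonomy.

Section \ref{s:nondeg} collects the local facts we need. Section \ref{s:periods}
defines the invariants, and Section \ref{s:corr} constructs the corrections. Section
\ref{s:class} treats generic systems, proves the two theorems and gives examples.

\section{Nondegenerate singularities}\label{s:nondeg}

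\subsection{Boxes and first integrals}

A {\it model} is a product of blocks of the following types, in which every coordinate
has modulus less than some $\delta>0$:
\begin{itemize}
\item {\it regular}: $(q,\theta)\in\R^2$;
\item {\it elliptic}: $z\in\C$, with $q=|z|^2/2$ and $\theta=\arg z$;
\item {\it hyperbolic}: $(z,w)\in\R^2$, with $c=zw=q$ and $\theta=\log|z|$;
\item {\it focus-focus}: $(z,w)\in\C^2$, with $c=zw=q_1+iq_2$ and
$\theta_1-i\theta_2=\log z$.
\end{itemize}
The symplectic form is $\sum dq_j\wedge d\theta_j$, and the flow of $q_j$ is
$\partial/\partial\theta_j$. We call the last two types {\it real} and {\it complex
saddle blocks}. Their symplectic form is $\re(dw\wedge dz)$. It is preserved by
$(z,w)\mapsto(w,-z)$ and by complex conjugation.

A {\it first integral} is a smooth function commuting with all $q_j$. A {\it local
fiber} is a component of a level set of $q=(q_1,\dots,q_n)$. A {\it sheet} is obtained
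by imposing one of the conditions $z>0$, $z<0$, $w>0$, $w<0$ in each real saddle block,
and one of $z\ne0$, $w\neq0$ in each complex one. Two sheets are {\it adjacent} if they
meet and differ in exactly one block.

\begin{lem}\label{lem:integrals}
A first integral on a sheet $S$ is a smooth function $f_S(q)$. Conversely, functions
$f_S(q)$ which are given on all sheets and agree on the intersections of adjacent
sheets extend uniquely to a first integral on the model. The Taylor series of $f_S$ at
$q_0$ is then the same for all sheets which meet a given local fiber over $q_0$.
\end{lem}

{\it Proof}. On $S$ the map $q$ has connected fibers and, apart from the elliptic
blocks, is a submersion. So the first claim follows from Whitney's theorem that a
smooth even function is a smooth function of the square \cite{Wh}.

If $S$ and $\tilde S$ are adjacent, then $f_S$ and $f_{\tilde S}$ have the same Taylor
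series on the closure of $q(S\cap\tilde S)$. Any two sheets meeting a local fiber over
$q_0$ are linked by adjacencies for which $q_0$ lies in this closure. This proves the
last claim, and shows that the $f_S$ define a function $f$ on the model. Fixing a
closed quadrant in each real saddle block covers the model by finitely many convex
pieces. On each piece $f$ is the restriction of some $f_S\circ q$, and the jets agree
where the pieces meet. So $f$ is smooth. $\blacksquare$

In particular the derivatives $\partial f/\partial q_j$ are again first integrals.

We call a system {\it nondegenerate} if near each fiber it has a moment map $F$ with
the following property: each point is the center of a {\it box}, that is, a symplectic
chart onto a model in which the $F_i$ are first integrals and $\partial F/\partial q$
is invertible. This is the normal form of Vey \cite{Vey} and Eliasson \cite{El}. We
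take it as the definition, since the literature on smooth points of mixed type may be
incomplete (see \cite{KO}). From now on only such moment maps are used.

We take boxes so small that $q\mapsto F$ is a diffeomorphism on each sheet. A first
integral then has a Taylor series in $F$ at each point, and this series is locally
constant along the fibers. A point is {\it toric} if its box has no saddle block, and
{\it pure} if it has exactly one. The toric points of a box are those of its sheets.

\subsection{Tame and generic systems}\label{ss:hyp}

Consider the pairs consisting of a point of a fiber $N$ and a non-regular block at that
point. A connected component of the set of these pairs is a {\it branch} of $N$. We say
that $F$ sends a branch into a set if, in small boxes along the branch, it sends the
zero set of the corresponding block into that set. A nondegenerate system is {\it tame}
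if it satisfies:

\begin{quote}
{\bf (T)} {\it Near each fiber $N$ there is a moment map which, near each point of $N$,
sends each elliptic or hyperbolic branch into a nonsingular real-analytic
hypersurface.}
\end{quote}

It is {\it generic} if it satisfies the next two conditions, the first of which implies
(T):

\begin{quote}
{\bf (G1)} {\it Near each fiber $N$ there is a moment map, vanishing on $N$, which
sends the elliptic and hyperbolic branches of $N$ into pairwise distinct coordinate
hyperplanes.}

{\bf (G2)} {\it Among the pure points, those whose fiber contains only one non-toric
orbit are dense.}
\end{quote}

Analytic systems satisfy (T), because $F$ is an analytic function of $q$ in an analytic
box. So do the systems whose bifurcation diagram near each fiber can be straightened to
that of a model. If in addition each fiber has only one compact orbit, the system is
generic, since every branch contains a compact orbit. Conditions (G1) and (G2) also
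allow, for instance, a fiber with two hyperbolic circles whose bifurcation curves cross
transversally.

\subsection{Translations}

We identify $t\in\R^n$ with the covector $\sum t_i\,dF_i$, and write $t\cdot m$ for the
image of $m$ under the time-one map of $\sum t_iF_i$. A cycle on a regular torus has a
{\it period} $t$, which is the differential of its action.

Let $\cZ$ be the sheaf on $M$ of differentials of local first integrals. A section $b$
of $\cZ$ defines a {\it translation} $m\mapsto b(m)\cdot m$. If $\Phi$ is a symplectic
map which preserves $F$, then so is $b\cdot\Phi:m\mapsto b(m)\cdot\Phi(m)$. We have
$\pi_*\cZ=\cZ^1$, because the local primitives of $b$ which vanish on a given fiber fit
together.

The {\it vanishing periods} of a box are the forms $2\pi\,dq$ of its elliptic blocks
and $2\pi\,d\im c$ of its complex blocks. The {\it elliptic directions} are the real
linear combinations of the former. A {\it standard section} through a toric point is
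the set $\{\theta=0\}$ in a box centered there, regarded as a section of $F$.

\begin{lem}\label{lem:toric}
Let $m$ be a toric point.

a) If $m'$ is a regular point near $m$, $t\cdot m'=m'$, and $t$ is close enough to an
elliptic direction, then $t$ is an integer combination of vanishing periods.

b) Two standard sections through $m$ differ by the translation by some $b\in\cZ_m$ for
which $b(m)$ is an elliptic direction. A germ of symplectomorphism which fixes $m$ and
preserves $F$ is a translation of this kind.
\end{lem}

{\it Proof}. a) Write $t=\sum t_j\,dq_j$. The $t_j$ of the regular blocks are small, so
the trajectory stays in the box, where it adds $t_j$ to $\theta_j$.

b) By a), the elliptic functions $q_k$ of two boxes at $m$ are integer combinations of
each other. Each family maps onto a corner of an orthant, so they agree up to order.
Hence the change of chart commutes with the rotations of the elliptic blocks. By
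Whitney's theorem, all the angles $\theta_j$ of the first box are smooth functions of
$q$ on the second section. The form $b=\sum\theta_j\,dq_j$ carries the first section to
the second, and it is closed because both are Lagrangian. Finally, a symplectomorphism
which preserves $F$ sends boxes to boxes and commutes with translations.
$\blacksquare$

The next lemma is sketched in \cite{Z2} for stable singularities. A local version is
in \cite{MZ}.

\begin{lem}\label{lem:H7}
Let $\varphi$ be a symplectomorphism defined near a fiber $N$ and preserving $F$.
Suppose that near a toric point $m_0\in N$ it is the translation by $b\in\cZ_{m_0}$.
Then $b$ extends to a section of $\cZ$ near $N$ whose translation is $\varphi$.
\end{lem}

{\it Proof}. Call $p\in N$ good if near $p$ the map $\varphi$ is the translation by a
section of $\cZ$ whose value at $p$ is $b(m_0)$. Such a germ is unique, by Lemma
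\ref{lem:toric} a) applied in each sheet. So it suffices to show that the open set of
good points is closed.

Take a box centered at a limit of good points. Some sheet $S$ contains a good point.
Since $\varphi$ commutes with translations, it is the translation by a closed form
$b_S(F)$ on the part of $S$ where $F$ is near $F(N)$. Let $\tilde S$ be adjacent to
$S$, and let $m\in\tilde S\cap N$. The map $(-b_S)\cdot\varphi$ is the identity on the
corresponding part of $S\cap\tilde S$, which accumulates at $m$. So it fixes $m$, and by
Lemma \ref{lem:toric} b) it is a translation by some $\tilde b$ near $m$. By Lemma
\ref{lem:toric} a), after subtracting vanishing periods we have $\tilde b=0$ on
$S\cap\tilde S$ near $m$. Hence $m$ is good, and $b_{\tilde S}=b_S+\tilde b$ agrees with
$b_S$ on $S\cap\tilde S$. Thus all sheets contain good points, and the center is good
by Lemma \ref{lem:integrals}. $\blacksquare$

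By Lemmas \ref{lem:toric} and \ref{lem:H7}, every nondegenerate system satisfies (H7).
Taking $\varphi=\mathrm{id}$ shows that the vanishing periods along $N_x$ extend to
elements of $\cR_x$. Let $\Lambda_x$ be the group they generate. For $y$ near $x$, the
group $\Lambda_y$ consists of restrictions of elements of $\Lambda_x$. By Lemma
\ref{lem:toric} a), evaluation at $x$ embeds $\Lambda_x$ as a discrete subgroup of
$\R^n$. So a basis of $\Lambda_x$ is linearly independent at and near $x$, and
\begin{equation}\label{eq:discrete}
\text{an element of $\Lambda_x$ which is small at a point near $x$ is zero.}
\end{equation}

\subsection{Homeomorphisms}

Let $\Psi$ be a homeomorphism between saturated open sets of two nondegenerate systems,
which preserves the fibrations and the actions. We identify the bases by $\psi$. If $F$
and $F'$ are moment maps for $M$ and $M'$, the matrices $\partial F/\partial F'$ and
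$\partial F'/\partial F$ are continuous, and inverse to each other on the dense set of
regular fibers. So $F$ is a moment map for $M'$ too, and we use it for both systems.

\begin{lem}\label{lem:position}
For $p\in M$ there are boxes $B$ at $p$ and $B'\supset\Psi(B)$ at $\Psi(p)$, with the
same blocks, such that:

a) In each non-regular block, $z'\circ\Psi$ and $z$ have the same zero set, and so do
$w'\circ\Psi$ and $w$. In a hyperbolic block, $w'\circ\Psi$ has the sign of $w$, and
$z'\circ\Psi$ has either everywhere the sign of $z$ or everywhere that of $-z$.

b) The functions $\tilde q=q'\circ\Psi$ are first integrals. In elliptic blocks
$\tilde q=q$, and in complex blocks $\im\tilde c=\im c$. In both cases $z'\circ\Psi$ has
degree $1$ around $\{z=0\}$.
\end{lem}

{\it Proof}. At a point with $r$ regular, $h$ hyperbolic and $f$ focus-focus blocks,
the local homology of the fiber has Poincar\'e polynomial $t^r(3t)^h(t+2t^2)^f$. So
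$\Psi$ preserves the number of blocks of each type.

The points of a box at which exactly one non-regular block vanishes form one connected
piece for each such block. Hence $\Psi$ matches the blocks of $B$ with those of $B'$,
and preserves their zero sets. For a saddle block it also preserves $\{c=0\}$, which is
the union of the local fibers through the zero set. It therefore permutes the four
half-axes and quadrants of a real block by a symmetry of the square, and it permutes
the two planes of a complex block. Applying $(z,w)\mapsto(w,-z)$ in $B'$ as often as
needed gives a).

Now $\Psi$ sends sheets into sheets, where $q'$ is a smooth function of $F$. So the
$\tilde q_j$ are first integrals by Lemma \ref{lem:integrals}. In an elliptic or complex
block, $z'\circ\Psi$ has degree $\pm1$ on the vanishing circle of that block, and degree
$0$ on those of the other blocks. Equality of periods gives $\tilde q=\pm q$ or
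$\im\tilde c=\pm\im c$, with the same sign. In the elliptic case the sign is $+$, since
$q,\tilde q\ge0$. In the complex case we make it $+$ by conjugation. $\blacksquare$

\section{Periods of singular fibers}\label{s:periods}

The regularization in this section is that of \cite{DMT,Vu}, applied to all loops of a
fiber. For $c$ real or complex, put $\ell(c)=\re(c\log c-c)$. In the complex case this
is defined modulo $2\pi\mathbb Z\,\im c$. A function is {\it flat} on a set if its
Taylor series vanishes at every point of the set.

\subsection{The logarithmic term}

\begin{lem}\label{lem:log}
Let $c$ and $\tilde c$ be submersions, both real or both complex, on a domain with
corners in $\R^n$. Assume that they have the same zero set $W$, transverse to the
faces, and that $g=\tilde c-c$ is real.

a) If $g$ is flat on $W$, then $\ell(\tilde c)-\ell(c)$ is smooth, and flat on $W$.

b) Suppose that $\ell(\tilde c)-\ell(c)$ is smooth, up to the initial point, along
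every short segment which leaves $W$ transversally into the interior of the domain. In
the real case, assume this on one side of $W$ only. Then $g$ is flat on $W$.
\end{lem}

{\it Proof}. For suitable determinations of the logarithms,
$$\ell(\tilde c)-\ell(c)=g\log|c|+g\int_0^1\log|1+tg/c|\,dt .$$
This gives a). In general $g/c$ is bounded, and hence so is the integral. If $g$ is not
flat at some point of $W$, then on a generic segment from that point, with parameter
$\rho$, we have $g=a\rho^k+O(\rho^{k+1})$ with $a\neq0$. Then
$\ell(\tilde c)-\ell(c)=a\rho^k\log\rho+O(\rho^k)$, which is not smooth.
$\blacksquare$

\subsection{Birkhoff series and regularized periods}

Let $N=N_x$. A {\it step} is a path in $N$ with toric endpoints, lying in a box
centered on $N$. It is required either to stay in one sheet $S=\tilde S$, or to go from
a sheet $S$ to an adjacent sheet $\tilde S$ through a single pure point. A step of the
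second kind is a {\it passage}. Let $H$ be the germ at $F(x)$ of the closure of
$F(S\cap\tilde S)$.

Take standard sections $s$ and $\tilde s$ through the endpoints. Over the regular
values in $H$ we have $\tilde s=\tau\cdot s$, where the translation takes place inside
the box. The form $\tau$ is defined modulo vanishing periods. If $S=\tilde S$, it is
smooth and closed by Lemma \ref{lem:toric}, and we put $\tau^{\rm reg}=\tau$.

For a passage, choose the coordinates of the block which is crossed so that the path
goes from $\{z=0\}$ to $\{w=0\}$. Between sections $w=\text{const}$ and
$z=\text{const}$, the function $\log z$ increases by $\text{const}-\log c$. Therefore
\begin{equation}\label{eq:tau}
\tau=-d\ell(c)+\tau^{\rm reg},
\end{equation}
with $\tau^{\rm reg}$ smooth and closed.

A {\it chain} is a loop made of steps. The central local fiber of a box is
contractible, and any two of its toric points are joined by steps. So every loop in an
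open subset of $N$ is freely homotopic, in that subset, to a chain. Let $\hat\cZ_x$ be
the space of formal closed 1-forms at $F(x)$.

\begin{define}
The {\it Birkhoff series} of a passage is the Taylor series of $\re c$, as a function
of $F$, at $F(x)$. The {\it regularized period} $T(\gamma)\in\hat\cZ_x/\Lambda_x$ of a
chain $\gamma$ is the Taylor series of the sum of the forms $\tau^{\rm reg}$ of its
steps.
\end{define}

Changing a section at a junction changes two consecutive terms by opposite amounts.
Changing the box of a passage leaves $\tau$ unchanged modulo vanishing periods, and
$\im c$ unchanged up to conjugation (Lemma \ref{lem:position} for the identity map). By
Lemma \ref{lem:log}, it then changes $\re c$ and $\tau^{\rm reg}$ by terms which are
flat on $\{c=0\}$. Thus both notions are symplectic invariants. On a regular fiber,
$T(\gamma)$ is the Taylor series of the usual period.

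By Lemma \ref{lem:position}, a homeomorphism $\Psi$ which preserves the actions sends
short steps to steps, and it identifies the groups $\Lambda_x$ of the two systems. We
say that it {\it preserves} the Birkhoff series, or the regularized periods, if each
passage, or each chain, has the same invariant as its image.

For a chain $\gamma$, let $H_\gamma$ be the intersection of the sets $H$ of its steps.
If $v\in H_\gamma$ is near $F(x)$, the sections at the two ends of each step lie, over
$v$, in the same local fiber. Joining them there gives a loop $\gamma_v$ in a fiber
over $v$. When that fiber is regular, the period of $\gamma_v$ is the sum of the forms
$\tau$ at $v$, modulo vanishing periods.

\section{Corrections of a homeomorphism}\label{s:corr}

In this section $\Psi$ preserves the actions and the Birkhoff series.

\subsection{Local corrections}

\begin{define}
A {\it correction} of $\Psi$ on an open set $W\subset M$ is a pair $(\Phi,u)$. Here
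$\Phi:W\to M'$ is a symplectic local diffeomorphism such that $\Phi(m)$ always lies in
the orbit of $\Psi(m)$, and $u$ is a continuous covector function on the regular points
of $W$ such that $\Phi(m)=u(m)\cdot\Psi(m)$. We require that at each toric point $u$
has a limit modulo the elliptic directions.
\end{define}

We often denote a correction by $u$ alone. The first part of the next proof extends the
treatment of flat terms in \cite{Vu}.

\begin{lem}\label{lem:local}
Every point $p$ has a neighborhood which carries a correction.
\end{lem}

{\it Proof}. Take boxes as in Lemma \ref{lem:position}. In each saddle block, every
local fiber in $\{c=0\}$ contains a passage through that block. So $\tilde c-c$ is flat
on $\{c=0\}$. In particular $\tilde c/c$ is smooth, and positive in real blocks, where
$\Psi$ therefore preserves the signs of both $z$ and $w$.

Define $\Phi$ by the cotangent lift formulas $q'=\tilde q$ and
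$\theta_i'=\theta_i+\eta_i$, where
$$\eta_i=\sum_j\theta_j\Big(\frac{\partial q_j}{\partial\tilde q_i}-\delta_{ij}\Big).$$
If $\theta_j$ is an argument, its coefficient is zero, by Lemma \ref{lem:position} b).
If $\theta_j=\log|z|$, its coefficient is flat on $\{zw=0\}$. Hence the $\eta_i$ are
smooth on the whole box, and they vanish at $p$. In the non-regular blocks the formulas
read
$$z'=ze^{i\eta_j}\ \text{ (elliptic)},\qquad
z'=ze^{\eta},\quad w'=we^{-\eta}\,\tilde c/c\ \text{ (saddle)},$$
with $\eta=\eta_j$ in a real block and $\eta=\eta_j-i\eta_{j+1}$ in a complex one. So
$\Phi$ is smooth near $p$. It is symplectic, because
$\sum\theta_i'\,d\tilde q_i=\sum\theta_j\,dq_j$ on a dense set. The points $\Phi(m)$
and $\Psi(m)$ have the same $q'$, the same vanishing coordinates and the same signs, so
they lie in one orbit.

Put $u=\sum(\theta_j'\circ\Phi-\theta_j'\circ\Psi)\,d\tilde q_j$. In a saddle block the
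difference of the angles is given by
$$\log\frac{z'\circ\Phi}{z'\circ\Psi}=-\log\frac{w'\circ\Phi}{w'\circ\Psi}.$$
This has a continuous determination on $\{(z,w)\neq0\}$: in the real case the ratios
are positive, and in the complex case the set is simply connected. In an elliptic block
the ratio of $z'\circ\Phi$ and $z'\circ\Psi$ has degree $0$, so its argument has a
continuous determination on $\{z\ne0\}$. Thus $(\Phi,u)$ is a correction.
$\blacksquare$

\begin{lem}\label{lem:torsor}
The corrections form a torsor under $\cZ$, for the action
$(\Phi,u)\mapsto(b\cdot\Phi,u+b)$.
\end{lem}

{\it Proof}. We must show that the difference $b=u_1-u_2$ of two corrections extends to
a section of $\cZ$. At a toric point $m$, let $t$ represent the limit of $b$ modulo the
elliptic directions. These directions act through a compact torus which fixes
$t\cdot\Phi_2(m)$, so $\Phi_1(m)=t\cdot\Phi_2(m)$. By Lemma \ref{lem:toric} b),
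$\Phi_1=(t+b_0)\cdot\Phi_2$ near $m$, with $b_0\in\cZ_m$ and $b_0(m)$ elliptic. By
Lemma \ref{lem:toric} a), $b-t-b_0$ is an integer combination of vanishing periods. Its
coefficients are constant, since the regular points of a box form a connected set. So
$b$ is a section of $\cZ$ on the toric points, and it extends by Lemma
\ref{lem:integrals}. $\blacksquare$

\subsection{Holonomy}

Taylor series of sections of $\cZ$ are locally constant along $N_x$. So the torsor of
corrections induces a flat bundle of affine spaces over $N_x$. Its holonomy is a
homomorphism
$$\kappa_x:\pi_1(N_x)\to\hat\cZ_x .$$

Let $\gamma$ be a chain whose steps lie in small boxes $B_1,\dots,B_k$ with corrections
$u_1,\dots,u_k$. Near the junction $m_l$ of steps $l$ and $l+1$ (indices modulo $k$),
write $u_l-u_{l+1}=b_l(F)$. Put $b_\gamma=\sum b_l$.

\begin{lem}\label{lem:holonomy}
a) For $v\in H_\gamma$ near $F(x)$, the holonomy along $\gamma_v$ is the Taylor series
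of $b_\gamma$ at $v$.

b) $\kappa_x(\gamma)\equiv T(\gamma)-T(\Psi\circ\gamma)$ modulo $\Lambda_x$. In
particular $\kappa_x=0$ if $N_x$ is regular.
\end{lem}

{\it Proof}. Each $u_l$ gives a flat section over the local fibers of $B_l$. This
proves a), and fixes our sign convention.

For b), use the corrections $(\Phi_l,u_l)$ of Lemma \ref{lem:local}, and compute modulo
vanishing periods. Take standard sections $s_l$ through $m_l$ and $s_l'$ through
$\Psi(m_l)$. Write $\Phi_l\circ s_{l-1}=a_l\cdot s'_{l-1}$ and
$\Phi_l\circ s_l=\tilde a_l\cdot s_l'$, with translations inside $B_l'$. Since $u_l$ is
also a translation inside $B_l'$, we have $b_l\equiv\tilde a_l-a_{l+1}$. Since $\Phi_l$
commutes with translations, $\tilde a_l-a_l\equiv\tau_l-\tau_l'$, where $\tau_l'$
belongs to the image step. Hence $b_\gamma\equiv\sum(\tau_l-\tau_l')$. By Lemma
\ref{lem:log} a), the logarithmic terms in (\ref{eq:tau}) cancel up to flat forms.
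$\blacksquare$

\subsection{Gluing}

Closed semianalytic sets are regularly situated \cite{Lo}, and Whitney fields can be
glued along regularly situated sets \cite[Chapter I]{Ma}. We use this in the following
form.

\begin{quote}
{\bf (\L)} {\it Let $X_1,\dots,X_k$ be germs at $0$ of closed semianalytic subsets of
$\R^n$. Let $f_1,\dots,f_k$ be smooth germs such that each $f_a-f_b$ is flat on
$X_a\cap X_b$. Then there is a smooth germ $f$ such that each $f-f_a$ is flat on
$X_a$.}
\end{quote}

\begin{prop}\label{prop:glue}
Let $M$ be tame.

a) If $\kappa_y=0$ for all $y$ near $x$, there is a correction near $N_x$.

b) If $\kappa_y$ takes values in $\Lambda_y$ for all $y$ near $x$, there is a
symplectomorphism between saturated neighborhoods of $N_x$ and $\Psi(N_x)$ which
induces the same map on orbits as $\Psi$.
\end{prop}

{\it Proof}. Put $N=N_x$, and take $F$ as in (T), with $F(x)=0$. Cover $N$ by finitely
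many large boxes, and then by finitely many small boxes, so that any two small boxes
which meet lie in a common large box. Let each box $B$ be centered on $N$ and carry a
correction $u_B$. Pick a point of $N$ in each sheet of each box. Call these points
$m_1,\dots,m_k$, and choose a correction $u_i$ near each $m_i$.

Form the graph with vertices $1,\dots,k$ and an edge $e=(B,i,j)$ whenever $m_i$ and
$m_j$ lie in equal or adjacent sheets of $B$. Each edge defines a step, and by (T) its
set $H_e$ is closed and semianalytic. For a path $\gamma$ in the graph, let $H_\gamma$
be the intersection of the sets $H_e$ of its edges.

Choose $\lambda_{B,i}\in\Lambda_x$, for $m_i\in B$, so that the sum of
$\lambda_{B,j}-\lambda_{B,i}$ along any closed path $\gamma$ is $\kappa_x(\gamma)$. This
is done with a spanning tree of the incidence graph of boxes and points, which maps to
$N$ because each $N\cap B$ is contractible. In case a), take all $\lambda_{B,i}=0$. Near
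$m_i$ write
$$u_B-u_i-\lambda_{B,i}=df_{B,i}(F),$$
where $f_{B,i}$ is smooth near $0\in\R^n$ and $f_{B,i}(0)=0$. Let $f_\gamma$ be the sum
of $f_{B,j}-f_{B,i}$ along a path $\gamma$.

{\it If $\gamma$ is a simple closed path, then $f_\gamma$ is flat on $H_\gamma$ near
$0$.} Indeed, by Lemma \ref{lem:holonomy} a) and the hypothesis, the Taylor series of
$df_\gamma$ at $v\in H_\gamma$ is that of an element of $\Lambda_x$. As $df_\gamma(0)=0$,
this element is zero by (\ref{eq:discrete}). Points of the semianalytic germ $H_\gamma$
are joined to $0$ by piecewise smooth arcs in $H_\gamma$, so $f_\gamma$ vanishes there
too.

Next we construct germs $g_1,\dots,g_k$ such that $g_j-g_i-f_\gamma$ is flat on
$H_\gamma$ for every simple path $\gamma$ from $i$ to $j$. Suppose that
$g_1,\dots,g_{j-1}$ are known. We need $g_j$ to have the jets of $g_i+f_\gamma$ on
$H_\gamma$, for finitely many pairs $(i,\gamma)$ with $i<j$. Two such conditions, for
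$(i,\gamma)$ and $(i',\gamma')$, agree on $H_\gamma\cap H_{\gamma'}$. This is because
$\gamma$ followed by the inverse of $\gamma'$ becomes a simple path from $i$ to $i'$
when simple closed paths are removed from it. So $g_j$ exists by (\L).

On the sheet of $B$ which contains $m_i$, put $b_B=d(g_i-f_{B,i})(F)$. These forms
agree on equal or adjacent sheets. By Lemma \ref{lem:integrals} they define a section
of $\cZ$ on the part of $B$ where $F$ is small. Near $m_i$ we have
$$u_B+b_B=u_i+dg_i+\lambda_{B,i}.$$
Every sheet contains some $m_i$. Hence the map $b_B\cdot\Phi_B$ of a small box agrees,
where $F$ is small, with that of any large box containing it. So these maps glue to a
symplectic local diffeomorphism $\Phi$ on a saturated neighborhood of $N$. In case a)
the functions $u_B+b_B$ glue as well.

It remains to see that $\Phi$ is bijective. On regular tori it commutes with
translations, and the period lattices of the two systems agree, so it is bijective
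there. A local diffeomorphism which is injective on a dense open set is injective. The
image of $\Phi$ is dense, and it is closed because $\Phi$ is proper over the base.
$\blacksquare$

\section{Characteristic classes and classification}\label{s:class}

\subsection{Generic systems}

Let $K$ be a saddle branch of a fiber $N$ which has only one block at each of its
points, so that $K\subset N$. Suppose that $\xi\in\R^n$ is, in suitable boxes along $K$,
a positive multiple of $d\re c$ on $N$. Near $K$, the flow of $\xi$ on $N$ then expands
$z$, contracts $w$ and fixes the other coordinates. In such a box, the components of
$N\setminus K$ are called {\it ends}. An end is {\it outgoing} if $w=0$ on it, and
{\it incoming} if $z=0$ on it.

\begin{lem}\label{lem:recurrence}
A component of $N\setminus K$ contains an outgoing end if and only if it contains an
incoming one.
\end{lem}

{\it Proof}. Suppose that a component $P$ contains an outgoing end and no incoming one.
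Then there is $\varepsilon_0>0$ such that the points of $P$ within $\varepsilon_0$ of
$K$ tend to $K$, uniformly, under the backward flow of $\xi$. Fix $m\in P$ on an
outgoing end. Its forward trajectory cannot come within $\varepsilon_0$ of $K$ at
arbitrarily late times, for then $m$ would lie in $K$. So it stays at distance greater
than $\varepsilon$ from $K$, for some $\varepsilon\in(0,\varepsilon_0)$.

Let $m_k\to m$ be points of regular tori. For large $k$, the backward trajectory of
$m_k$ comes closer than $\varepsilon$ to $K$. A linear flow on a torus is recurrent, so
the forward trajectory does too. Let $t_k>0$ be the first time at which it is at
distance $\varepsilon$. Then $t_k\to\infty$.

Along a subsequence, the arcs traced during $[0,t_k]$ converge to a compact connected
subset of $N\setminus K$ which contains $m$, and hence lies in $P$. Their endpoints
converge to a point of $P$ at distance $\varepsilon$ from $K$, whose whole backward
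trajectory stays at distance at least $\varepsilon$. This is a contradiction. The
converse follows by reversing time. $\blacksquare$

\begin{prop}\label{prop:birkhoff}
If $M$ satisfies {\rm(G2)} and $\Psi$ preserves the actions, then $\Psi$ preserves the
Birkhoff series.
\end{prop}

{\it Proof}. A passage can be displaced along the zero set of its block, and the
coefficients of both Birkhoff series then vary continuously. So by (G2) we may assume
that the fiber $N$ has only one non-toric orbit $K$. This orbit is compact and pure,
and the components of $N\setminus K$ are the finitely many toric orbits.

Take boxes $B$ and $B'$ as in Lemma \ref{lem:position} at a point of $K$, and use their
translates along $K$ and $\Psi(K)$. As functions of $F$, all translates have the same
$c$, respectively $\tilde c$, up to terms flat on $\{c=0\}$. Let $\xi$ be the value of
$d\re c$ on $N$. The map $\Psi$ sends outgoing ends to outgoing ends at one point of
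$K$, and hence at all points.

Start from an outgoing end. By Lemma \ref{lem:recurrence}, we can travel in its orbit
to an incoming end. From there cross $K$ to an outgoing end, choosing the side $c>0$ if
the block is real. Repeating this, we return to an orbit already visited. We get a
chain $\gamma$ with $k\geq1$ passages, all from an incoming to an outgoing end and all
on the same side. By (\ref{eq:tau}) and Lemma \ref{lem:log} a), for regular values
$v\in H_\gamma$ the periods of $\gamma_v$ and $\Psi\circ\gamma_v$ are
$$-k\,d\ell(c)+\text{smooth}\qquad\text{and}\qquad-k\,d\ell(\tilde c)+\text{smooth},$$
modulo vanishing periods. They are equal, so $\tilde c-c$ is flat on $\{c=0\}$ by Lemma
\ref{lem:log} b). Any passage through $K$ and its image have the Birkhoff series of
$\pm\re c$ and $\pm\re\tilde c$, with the same sign. $\blacksquare$

\begin{prop}\label{prop:kappa}
If $M$ is generic and $\Psi$ preserves the actions, then $\kappa_x=0$ for all $x$.
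\end{prop}

{\it Proof}. The holonomy is defined, by Proposition \ref{prop:birkhoff}. We use
induction on the number of hyperbolic branches of $N=N_x$. Take $F$ as in (G1).

If there are none, then for any chain $\gamma$ the set $H_\gamma$ contains regular
values tending to $0$. By Lemma \ref{lem:holonomy}, $b_\gamma$ is flat at these values,
and hence at $0$.

Otherwise let $K$ be a hyperbolic branch, sent into $\{F_1=0\}$, and put $\xi=dF_1$.
Two blocks at one point have independent conormals, so $K$ has only one block at each
point.

Let $\gamma$ be a chain with at most one passage through $K$. Then $H_\gamma$ contains
a half of the $F_1$-axis near $0$. For $v\ne0$ on this half-axis, the hyperbolic
branches of the fiber of $\gamma_v$ are sent into the hyperplanes of the hyperbolic
branches of $N$ other than $K$. By (G1) at that fiber, their conormals are independent,
so this fiber has fewer hyperbolic branches than $N$. By induction $b_\gamma$ is flat at
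$v$. Letting $v\to0$ gives $\kappa_x(\gamma)=0$.

In particular the flat bundle has a flat section $f$ over $N\setminus K$. The ends form
a four-sheeted covering $\hat K$ of $K$. Near a point of $K$, extend $f$ from each of
the four ends and take the average. This defines a flat section $g$ near $K$. The
difference $g-f$ is a constant $a(r)$ on each component $r$ of $\hat K$. Each $r$ is
either incoming or outgoing, and lies in one component $P(r)$ of $N\setminus K$.

Suppose that $r$ is incoming, $r'$ is outgoing and $P(r)=P(r')$. Over any point of $K$,
they contain adjacent ends. So there is a chain which runs in $P(r)$ from $r'$ to $r$
and returns by one passage through $K$. Its holonomy $\pm(a(r)-a(r'))$ is zero. By Lemma
\ref{lem:recurrence}, it follows that $a(r)$ depends only on $P(r)$. After adding a
constant on each component of $N\setminus K$, the section $f$ agrees with $g$. So the
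flat bundle is trivial. $\blacksquare$

\subsection{Characteristic classes}

The rest of the argument uses the cohomological scheme of \cite{DD,Z2}. Given a rough
equivalence, let $\mathcal S$ be the sheaf on $O$ of compatible symplectomorphisms. Two
local sections differ by a symplectomorphism which preserves every orbit. So if (H7)
holds and $\mathcal S$ has a section near every point, then $\mathcal S$ is a torsor
under $\cZ^1/\cR$. Its class is the Lagrangian class $\mu_L$. The Chern class is
$\mu_C=\Delta\mu_L$, where $\Delta$ appears in the exact sequence
\begin{equation}\label{eq:exact}
H^1(O,\cR)\to H^1(O,\cZ^1)\to H^1(O,\cZ^1/\cR)
\stackrel{\Delta}{\to}H^2(O,\cR).
\end{equation}

For a nondegenerate system, each fiber is a whole level set of $F$ in a small saturated
neighborhood. So functions of local moment maps give smooth partitions of unity on $O$,
and $H^1(O,\cZ^1)=H^2(O,\R)$.

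\subsection{Proofs of the classification theorems}

{\it Proof of Theorem \ref{thm:tame}}. Over $O\setminus\Sigma$, Lemma
\ref{lem:holonomy} b) shows that $\kappa_y$ takes values in $\Lambda_y$. So
$\mathcal S$ has local sections there by Proposition \ref{prop:glue} b), and (H7) holds
there by Lemma \ref{lem:H7}. Near $\Sigma$ both facts are assumed. Thus $\mathcal S$ is
a torsor, and it has a global section exactly when $\mu_L=0$. $\blacksquare$

{\it Proof of Theorem \ref{thm:generic}}. By Propositions \ref{prop:birkhoff},
\ref{prop:kappa} and \ref{prop:glue}, the sheaf $\mathcal S$ has local sections. This
gives the first assertion and a).

Assume (ii), and call the homeomorphism $\Psi$. By the same propositions, it has a
correction near every fiber. By Lemma \ref{lem:torsor}, the corrections on saturated
sets form a torsor under $\cZ^1$. The map $(\Phi,u)\mapsto\Phi$ sends this torsor to
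$\mathcal S$. So $\mu_L$ comes from $H^1(O,\cZ^1)$, and (i) holds.

Assume (i). By (\ref{eq:exact}) there are local sections $\Phi_i$ of $\mathcal S$ with
$\Phi_i=b_{ij}\cdot\Phi_j$, where $(b_{ij})$ is a cocycle in $\cZ^1$. For a partition of
unity $(\rho_k)$, put $a_i=\sum_k\rho_kb_{ik}$. Then $a_i-a_j=b_{ij}$, so the maps
$(-a_i)\cdot\Phi_i$ glue to a compatible diffeomorphism $\Phi$, which preserves the
actions. Translation by $-a_i$ is the time-one map of a vector field $X$ with
$L_X\omega'=da_i$, and its flow preserves $da_i$. Hence
$\Phi^*\omega'=\omega+\pi^*\beta$, where $\beta=da_i$ does not depend on $i$. This is
(iii), which implies (ii). $\blacksquare$

When $\mu_C=0$, the sequence (\ref{eq:exact}) shows that the only remaining invariant
lies in the quotient of $H^2(O,\R)$ by the image of $H^1(O,\cR)$.

\subsection{Some examples}

\begin{example}
The smoothness of $\psi$ cannot be dropped. Near a figure-eight fiber in one degree of
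freedom, the base is a tripod, and the action gives a length parameter on each leg. Any
two such germs of bases are isometric. Yet these singularities have infinitely many
symplectic moduli \cite{DMT}.
\end{example}

\begin{example}
Neither of the two extra families of invariants can be left out of Theorem
\ref{thm:tame}. Both phenomena are familiar from the conjugacy theory of flows on
surfaces \cite{BF}. On the 2-torus take $F=\cos\phi_1+\cos\phi_2$ and the form
$\rho\,d\phi_1\wedge d\phi_2$, at first with $\rho=1$. The fiber $N=\{F=0\}$ consists of
two saddles and four edges, and every nearby circle runs along all four edges.

Now let $\rho=1+\varepsilon(\cos\phi_1-\cos\phi_2)$. The added term is odd under the
exchange of $\phi_1$ and $\phi_2$, so the actions do not change. The ratio of the
eigenvalues at the two saddles becomes $(1+2\varepsilon)/(1-2\varepsilon)$. So the
Birkhoff series change, and the new system is not symplectically equivalent to the old
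one.

Alternatively, change $\rho$ in two flow boxes, so as to lengthen the time along one
edge by $\varepsilon$ and shorten it along another by $\varepsilon$. Near $N$ the
actions and the Birkhoff series stay the same. But the regularized period of a chain
which runs once along the first edge and avoids the second changes by
$\varepsilon\,dF$.
\end{example}

\end{document}
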